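\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[Quotients by random integral polynomials]{The distribution of the quotient of a polynomial ring\\ by random integral polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

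\begin{abstract}
Let $R_n$ be the quotient of $\Z[x_1,\dots,x_n]$ by $n+u$ independent copies of a random polynomial of fixed degree $d\ge2$. The coefficients are independent, obey a mild size bound, and are not too concentrated modulo any prime. For $u\ge 2$, we prove that $R_n$ converges in total variation, as $n\to\infty$, to an explicit distribution on finite commutative rings. The limit depends neither on $d$ nor on the laws of the coefficients. For example, $n+2$ random quadratic polynomials with coefficients in $\{0,1\}$ generate the unit ideal with probability tending to $6/\pi^2$. We deduce that the theorem of Nguyen and Wood on the surjectivity of a random integral matrix holds, with the same constant, for forms of every degree. Small residue fields are treated by computing the expected number of surjections onto a fixed finite ring. To exclude all large residue fields at once, we extend the swapping argument of Kahn, Koml\'os and Szemer\'edi from linear subspaces to chains of prime ideals.
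\end{abstract}

\maketitle

\section{Introduction}

All rings in this paper are commutative with unity, and the zero ring is allowed. We write $A=A_n:=\Z[x_1,\dots,x_n]$, and we study the quotient of $A$ by random polynomials as $n\to\infty$. The corresponding question for abelian groups concerns the quotient of $\Z^n$ by random vectors. Friedman and Washington \cite{FW} showed that its $p$-adic version, with Haar-random vectors, leads to the distribution of Cohen and Lenstra \cite{CL}. Wood \cite{Woo19} proved that this limit is universal, in the sense that it hardly depends on the laws of the entries.

Nguyen and Wood \cite{NW} then treated all primes simultaneously. Call a random integer $\xi$ \textbf{$\epsilon$-balanced} if
\[\Prob(\xi\equiv a \bmod p)\le 1-\epsilon\]
for every prime $p$ and every integer $a$. They showed that if $u\ge1$ and $X$ is an $n\times(n+u)$ matrix whose entries are independent copies of a polynomially bounded $\epsilon$-balanced integer, then
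\begin{equation}\label{NW}
\lim_{n\to\infty}\Prob(\operatorname{cok}(X)\simeq G)=\frac{1}{|\Aut(G)|\,|G|^u}\prod_{i=u+1}^\infty\zeta(i)^{-1}
\end{equation}
for every finite abelian group $G$. Our goal is the counterpart of \eqref{NW} for rings.

Throughout, we fix $0<\epsilon<1$, an integer $d\ge2$, and a non-decreasing sequence $H_n\ge3$ with $\log\log H_n=o(n)$.

\begin{defn}
A random polynomial $f\in A_n$ of degree at most $d$ is \textbf{$\epsilon$-balanced} if its coefficients are independent and at most $H_n$ in absolute value, and the coefficient of every monomial of degree at most $2$ is $\epsilon$-balanced.
\end{defn}

The coefficients may have different laws, and these may change with $n$. A polynomial with independent uniform coefficients in $\{0,1\}$ is an example with $\epsilon=1/2$. Given $u\in\Z$, we take independent copies $f_1,\dots,f_{n+u}$ of an $\epsilon$-balanced polynomial $f$ and set
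\[I:=(f_1,\dots,f_{n+u}),\qquad R_n:=A_n/I.\]

\begin{notn}
The \textbf{norm} $N(\m)$ of a maximal ideal $\m$ is the size of its residue field. Let $S$ be a finite ring and $\n$ a maximal ideal of $S$. Choose a surjection $A_n\to S$ with kernel $J$, and let $\m$ be the preimage of $\n$. We write
\[\delta_\n(S):=\dim_{A/\m}(J/\m J)-n.\]
This is the number of relations needed at $\n$ minus the number of generators. It does not depend on the surjection (Lemma \ref{delta}). We put
\[\nu_u(S):=\frac{1}{|\Aut(S)|\,|S|^u}\prod_{\n}\prod_{i=1}^\infty\left(1-N(\n)^{\delta_\n(S)-u-i}\right),\]
where $\n$ runs over the maximal ideals of $S$ and $\Aut(S)$ is the group of ring automorphisms.
\end{notn}

The following is our main result.

\begin{thm}\label{main}
Let $u\ge2$. For every finite ring $S$, we have
\[\lim_{n\to\infty}\Prob(R_n\simeq S)=\frac{\nu_u(S)}{\zeta(u)}.\]
These limits sum to $1$ over the isomorphism classes of finite rings, so the convergence holds in total variation. If $u\le1$, then $\Prob(R_n\simeq S)\to0$ for every finite ring $S$.
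\end{thm}

\begin{rmk}
The limit is positive exactly when $\delta_\n(S)\le u$ for all $\n$. The random quadratic terms cannot be dropped. If the $f_j$ have degree $1$, then $R_n/pR_n$ is zero or a polynomial ring over $\F_p$, so $\F_p\times\F_p$ never occurs.
\end{rmk}

We have $\nu_u(0)=1$ and $\nu_u(\Z/a\Z)=a^{-u}\prod_{p\mid a}\prod_{i\ge u}(1-p^{-i})$. Taking $S=0$, and then summing over $a$, gives the following.

\begin{cor}
Let $u\ge2$. As $n\to\infty$, the probability that $f_1,\dots,f_{n+u}$ generate the unit ideal of $\Z[x_1,\dots,x_n]$ tends to $1/\zeta(u)$. The probability that the additive group of $R_n$ is cyclic tends to
\[\prod_p(1-p^{-u})\Big(1+p^{-u}\prod_{i>u}(1-p^{-i})\Big).\]
\end{cor}

The case $G=0$ of \eqref{NW} gives the probability that $n+u$ random linear forms in $n$ variables have no nontrivial common zero over any field. The answer turns out to be the same in every degree.

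\begin{thm}\label{forms}
Let $u\ge1$. Let $g_1,\dots,g_{n+u}$ be independent copies of a random form of degree $d$ in $n$ variables whose coefficients are independent, $\epsilon$-balanced, and at most $H_n$ in absolute value. Then
\[\lim_{n\to\infty}\Prob\left(\begin{array}{c}g_1,\dots,g_{n+u}\text{ have no nontrivial}\\ \text{common zero over any field}\end{array}\right)=\prod_{i=u+1}^\infty\zeta(i)^{-1}.\]
\end{thm}

\subsection{Earlier work and the methods we use}

Zeta values govern random polynomial systems in two familiar regimes, both with a fixed number of variables. When the coefficients range over a growing box, large primes are controlled by the sieve of Ekedahl \cite{Eke}. When the degree grows, one has the closed point sieve of Poonen \cite{Poo}, which Bucur and Kedlaya \cite{BK} and Bruce and Erman \cite{BE} applied to several equations. Kozma and Zeitouni \cite{KZ} studied common zeros of polynomials with coefficients $\pm1$, also in growing degree. In our setting the degree is fixed and each coefficient may take only two values, so neither sieve applies. For a growing number of variables, Fusco and Bach \cite{FB} proved a Poisson law for the number of $\F_p$-solutions of a uniformly random system over $\F_p$.

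Sawin and Wood \cite{SW} solved the moment problem in a class of categories that includes finite rings. The limit in Theorem \ref{main} comes from the moments $|S|^{-u}$ by their M\"obius inversion, and we do not claim the measure itself as new. Wood's universality theorem has been extended from abelian groups to modules over a fixed ring, for instance by Cheong and Yu \cite{CY} and by Lvov \cite{Lvo}. The relations in those results are linear. We know of no earlier universality theorem in which the ring itself is the random object, even at a single prime.

Our computation of moments uses Wood's division of maps into codes and non-codes \cite{Woo17,Woo19}. As in \cite{CY}, we classify a map by an additive subgroup of the target, although the target has more structure, and then use the equations to see that this subgroup must respect that structure.

The main work is to exclude large residue fields, and here two difficulties appear that are absent for matrices. The first $n+1$ equations may leave exponentially many maximal ideals to be tested against the next one, whereas a determinant has only polynomially many prime factors. Moreover, the residue fields need not be prime fields, so they can have many additive subgroups. We use the idea of Kahn, Koml\'os and Szemer\'edi \cite{KKS} of swapping the equations for sparser ones, together with the level set argument of Hal\'asz \cite{Hal}. These ideas were developed further in \cite{TV}, and over finite fields in \cite{Map,NW}. To apply them to polynomials, we replace bases of a subspace by chains of prime ideals, which we count with the arithmetic B\'ezout inequality. A second swap, with quadratic forms over $\F_p$, handles the additive subgroups.

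\subsection{Separating small and large residue fields}

Every maximal ideal of $A$ has finite norm, and only finitely many have norm at most a given $B$. Let $R_n^{(B)}$ be the product of the localizations of $R_n$ at its maximal ideals of norm at most $B$.

For Theorem \ref{forms}, we shall need some independence. We call an event \textbf{nonlinear} if it is determined by the coefficients of the monomials of degree at least $2$ in $f_1,\dots,f_{n+u}$. For Theorem \ref{main}, only the sure event is needed.

\begin{thm}\label{small}
Let $u\in\Z$ and $B\ge2$, and put $\lambda_B:=\sum_{p^a\le B}p^{-au}/a$, the sum being over prime powers. Let $S$ be a finite ring whose maximal ideals have norm at most $B$. For any sequence of nonlinear events $\mathcal E=\mathcal E_n$, we have
\[\Prob(\mathcal E\text{ and }R_n^{(B)}\simeq S)=\Prob(\mathcal E)\,e^{-\lambda_B}\nu_u(S)+o(1).\]
\end{thm}

\begin{thm}\label{large}
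There are $c>0$ and $n_0$, depending only on $\epsilon$, $d$ and $(H_n)$, such that for all $n\ge n_0$, $u\ge2$ and $B\ge1$, we have
\[\Prob(R_n\text{ has a maximal ideal of norm}>B)\le3\sum_{q>B}\Big(\frac{3}{2q}\Big)^u+e^{-cn},\]
where $q$ runs over prime powers.
\end{thm}

\begin{rmk}
For $u=1$, Theorem \ref{small} describes the part of $R_n$ with bounded residue fields. We prove nothing about the remaining part in that case. In particular, we do not determine the probability that $R_n$ is cyclic when $u=1$.
\end{rmk}

\subsection{Moments}

Write $\Sur(R,S)$ for the set of surjective ring homomorphisms $R\to S$. The \textbf{$S$-moment} of $R_n$ is
\[\E|\Sur(R_n,S)|=\sum_{F\in\Sur(A,S)}\Prob(F(I)=0).\]
The ratio $|\Sur(A_n,S)|/|S|^n$ is the probability that $n$ uniform elements generate $S$, so it increases to $1$. Hence the next theorem shows that the $S$-moment tends to $|S|^{-u}$.

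\begin{thm}\label{moment}
For any $u\in\Z$, any finite ring $S$ and any sequence of nonlinear events $\mathcal E$, we have
\[\lim_{n\to\infty}\sum_{F\in\Sur(A,S)}\left|\Prob(\mathcal E\text{ and }F(I)=0)-\Prob(\mathcal E)|S|^{-n-u}\right|=0.\]
\end{thm}

Section \ref{secmass} studies the limit. Section \ref{secred} reduces everything to Theorems \ref{large} and \ref{moment}. We prove Theorem \ref{moment} in Section \ref{secmom}, and Theorem \ref{large} in Sections \ref{secchain} and \ref{seclarge}.

\section{The invariant $\delta_\n(S)$ and the total mass of $\nu_u$}\label{secmass}

\begin{lem}\label{delta}
The integer $\delta_\n(S)$ depends only on $S$ and $\n$.
\end{lem}

\begin{proof}
Any two finite lists of generators of $S$ are part of a common one, so it suffices to add one variable $y$ to a surjection $A\to S$. After subtracting an element of $A$ from $y$, we may assume that $y$ maps to $0$. The new kernel is $J'=J\oplus yA[y]$, and the new preimage of $\n$ is $\m'=\m\oplus yA[y]$. Then $\m'J'=\m J\oplus y\m'$, so $J'/\m'J'\simeq J/\m J\oplus A/\m$. Thus the dimension and the number of variables both increase by one.
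\end{proof}

\begin{exmp}
We have $\delta=1$ for $\Z/p^a\Z$ and for every finite field. The ring $\F_p[x,y,z]/(x,y,z)^2$ has $\delta=7-3=4$, so it appears in the limit only when $u\ge4$.
\end{exmp}

\begin{lem}\label{mass}
For $u\ge2$, we have $\sum_S\nu_u(S)=\zeta(u)$, where $S$ runs over the isomorphism classes of finite rings.
\end{lem}

\begin{proof}
Fix $q=p^a$ and a maximal ideal $\m\subset A_n$ of norm $q$. The completion $\hat A_\m$ is a compact Noetherian local ring of dimension $n+1$. Choose $n+u$ independent Haar-random elements of it. A non-maximal prime has infinite index, and hence measure zero. Therefore each new element almost surely lowers the dimension of the quotient as long as this dimension is positive. So the ideal generated by all the elements almost surely has finite index. It is proper with probability $q^{-n-u}$.

The proper ideals of finite index correspond to the $\m$-primary ideals $J\subset A$. Write $S=A/J$ and $\delta=\delta_{\m/J}(S)$. By Nakayama's lemma, our elements generate $J\hat A_\m$ exactly when they lie in it and span $J/\m J$. This has probability
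\[|S|^{-n-u}\prod_{i=1}^{n+\delta}(1-q^{\delta-u-i})=\frac{|\Aut(S)|}{|S|^n}\,\nu_u(S)\prod_{i>n+u}(1-q^{-i})^{-1}.\]
A finite ring $S$ arises as $A/J$ for exactly $|\Sur(A,S)|/|\Aut(S)|$ ideals $J$. Summing over $J$ and over all $\m$ of norm $q$, we obtain
\[\sum_{S}\frac{|\Sur(A_n,S)|}{|S|^n}\,\nu_u(S)=\frac{|\Sur(A_n,\F_q)|}{a\,q^{n+u}}\prod_{i>n+u}(1-q^{-i}),\]
where $S$ runs over finite local rings with residue field $\F_q$. Since $\nu_u\ge0$, monotone convergence shows that these rings have total mass $q^{-u}/a$.

Every finite ring is uniquely a product $\prod_iS_i^{k_i}$ with pairwise non-isomorphic local rings $S_i$. Its automorphism group has order $\prod_ik_i!\,|\Aut(S_i)|^{k_i}$, so its mass is $\prod_i\nu_u(S_i)^{k_i}/k_i!$. The total mass is therefore $\exp\big(\sum_{p,a}p^{-au}/a\big)=\zeta(u)$.
\end{proof}

\section{Reductions for Theorems \ref{main} and \ref{forms}}\label{secred}

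\subsection{Theorems \ref{small} and \ref{large} imply Theorem \ref{main}}

Take $B\ge2$ at least as large as the norms of the maximal ideals of $S$. If $R_n\simeq S$, then $R_n^{(B)}\simeq S$. When $u\le1$, we have $\lambda_B\to\infty$ as $B\to\infty$, so Theorem \ref{small} gives $\Prob(R_n\simeq S)\to0$.

Now let $u\ge2$. Suppose that $R_n$ has no maximal ideal of norm greater than $B$. Then it is a Noetherian Jacobson ring with finitely many maximal ideals, so it is Artinian and equals $R_n^{(B)}$. By Theorem \ref{large}, the events $R_n\simeq S$ and $R_n^{(B)}\simeq S$ therefore differ by an event of probability $O(1/B)+o(1)$. We let $n\to\infty$ and then $B\to\infty$. Since $\lambda_B\to\log\zeta(u)$, we get
\begin{equation}\label{indep}
\Prob(\mathcal E\text{ and }R_n\simeq S)=\Prob(\mathcal E)\frac{\nu_u(S)}{\zeta(u)}+o(1)
\end{equation}
for any sequence of nonlinear events $\mathcal E$. Together with Lemma \ref{mass}, this proves Theorem \ref{main}.

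\subsection{Deduction of Theorem \ref{forms}}

Polynomials in $A$ generate the unit ideal exactly when they have no common zero over any field. Let $\mathcal E_i$ be the event that the polynomials
\[g_j(0,\dots,0,1,x_{i+1},\dots,x_n),\qquad 1\le j\le n+u,\]
generate the unit ideal. We want the probability of $\mathcal E_1\cap\dots\cap\mathcal E_n$. These polynomials have $n-i$ variables, and their number exceeds $n-i$ by $u+i\ge2$. Every system to which we apply our theorems below has at least $n/2-1$ variables, so it is $\epsilon$-balanced for the sequence $(H_{2n+2})$ in place of $(H_n)$.

The events $\mathcal E_{i+1},\mathcal E_{i+2},\dots$ depend only on the terms of degree $d$ in the system defining $\mathcal E_i$. Applying \eqref{indep} repeatedly with $S=0$, we find for fixed $t$ that
\[\lim_{n\to\infty}\Prob(\mathcal E_1\cap\dots\cap\mathcal E_t)=\prod_{i=1}^t\zeta(u+i)^{-1}.\]
For $t<i\le n/2$, Theorem \ref{large} with $B=1$ shows that $\mathcal E_i$ fails with probability $O((3/4)^i)+e^{-cn/2}$. If some $\mathcal E_i$ with $i>n/2$ fails, then the forms have a zero in the projective subspace $x_1=\dots=x_{\lfloor n/2\rfloor}=0$. This subspace is covered by at most $n$ standard affine charts. On each chart the equations outnumber the variables by at least $n/2$, so Theorem \ref{large} makes a zero there exponentially unlikely. Hence the probability that some $\mathcal E_i$ with $i>t$ fails is $O((3/4)^t)+o(1)$. Letting $t\to\infty$ proves Theorem \ref{forms}.

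\subsection{Theorem \ref{moment} implies Theorem \ref{small}}

The following argument is a case of the M\"obius inversion in \cite{SW} that can be done by hand. Let $\mathfrak r$ be the intersection of the maximal ideals of $A$ of norm at most $B$. In this subsection, $\m$ runs over those ideals, and $J$ runs over the ideals with $A/J\simeq S$.

\begin{lem}\label{unique}
The number of $J$ with $J=I+\mathfrak rJ$ is $1$ if $R_n^{(B)}\simeq S$, and $0$ otherwise.
\end{lem}

\begin{proof}
By Nakayama's lemma, the condition says that $I\subset J$ and $I_\m=J_\m$ for all $\m$. If it holds, then $R_n^{(B)}=\prod_\m(A/J)_\m=A/J$, so $R_n^{(B)}\simeq S$ and $J$ is the kernel of $A\to R_n^{(B)}$. Conversely, suppose that $R_n^{(B)}\simeq S$. Each $(R_n)_\m$ is then finite, so it equals $R_n/\m^tR_n$ for large $t$. By the Chinese remainder theorem, $A\to R_n^{(B)}$ is surjective, and its kernel satisfies the condition.
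\end{proof}

For a module $V\simeq\bigoplus_\m(A/\m)^{c_\m}$, put $\len(V):=\sum_\m c_\m$ and $\kappa(V):=\prod_\m N(\m)^{c_\m(c_\m-1)/2}$. For any integer $s$, the $q$-binomial theorem gives
\begin{equation}\label{qbin}
\sum_{V'\subset V}\frac{\kappa(V/V')}{|V/V'|^{s}}\,z^{\len(V/V')}=\prod_\m\prod_{i=0}^{c_\m-1}\left(1+N(\m)^{i-s}z\right),
\end{equation}
where $V'$ runs over submodules. Take $s=0$, and consider the alternating sum of the coefficients of $z^0,\dots,z^t$. If $V=0$, it equals $1$. If $V\neq0$, the right-hand side has the form $(1+z)\sum_eb_ez^e$ with $b_e\ge0$, so the alternating sum is $(-1)^tb_t$.

Define
\[Z_e:=\sum_J\ \sum_{\substack{\mathfrak rJ\subset J'\subset J\\ \len(J/J')=e}}\kappa(J/J')\,\mathbf 1(I\subset J').\]
We apply the last observation to $V=J/(I+\mathfrak rJ)$ for each $J\supset I$. By Lemma \ref{unique},
\begin{equation}\label{bonf}
\sum_{e=0}^{2t+1}(-1)^eZ_e\le\mathbf 1(R_n^{(B)}\simeq S)\le\sum_{e=0}^{2t}(-1)^eZ_e.
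\end{equation}

Fix $e$. The rings $A/J'$ occurring in $Z_e$ have size at most $|S|B^e$, so they fall into finitely many isomorphism classes. Each $J'$ lies in a bounded number of ideals $J$, and $\kappa(J/J')$ is bounded. Theorem \ref{moment} thus lets us replace $\Prob(\mathcal E\text{ and }I\subset J')$ by $\Prob(\mathcal E)|A/J'|^{-n-u}$, with total error $o(1)$. By \eqref{qbin} with $V=J/\mathfrak rJ$ and $s=n+u$, it follows that $\E(\mathbf 1_{\mathcal E}Z_e)$ equals, up to $o(1)$, the product of $\Prob(\mathcal E)$ and the coefficient of $z^e$ in
\[G_n(z):=|S|^{-n-u}\sum_J\prod_\m\prod_{i=0}^{\dim(J/\m J)-1}\left(1+N(\m)^{i-n-u}z\right).\]

There are $(1+o(1))|S|^n/|\Aut(S)|$ ideals $J$. If $\m\supset J$ corresponds to $\n\subset S$, then $\dim(J/\m J)=n+\delta_\n(S)$. For the other $\m$ the dimension is $1$, and $(1+o(1))p^{an}/a$ of them have norm $p^a$. Hence $G_n$ converges locally uniformly to the entire function
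\[G(z):=\frac{e^{\lambda_Bz}}{|\Aut(S)|\,|S|^u}\prod_\n\prod_{i=1}^\infty\left(1+N(\n)^{\delta_\n(S)-u-i}z\right).\]
Multiply \eqref{bonf} by $\mathbf 1_{\mathcal E}$, take expectations, and let $n\to\infty$ and then $t\to\infty$. Since $G(-1)=e^{-\lambda_B}\nu_u(S)$, this gives Theorem \ref{small}.

\section{Fourier analysis on a finite ring and Theorem \ref{moment}}\label{secmom}

We may assume that $S\ne0$. Write $f=\sum_M\xi_MM$, where $M$ runs over monomials, and let the $\xi_M'$ be independent copies of the $\xi_M$.

\begin{lem}[cf.\ {\cite[Lemma 4.2]{Woo17}}]\label{decay}
There is $c_S>0$, depending only on $\epsilon$ and $|S|$, such that $|\E z^{\xi}|\le e^{-c_S}$ for every $\epsilon$-balanced $\xi$ and every $|S|$-th root of unity $z\ne1$.
\end{lem}

\begin{proof}
If $\xi'$ is an independent copy of $\xi$, then $1-|\E z^\xi|^2=\frac12\E|1-z^{\xi-\xi'}|^2$. Choose a prime dividing the order of $z$. With probability at least $\epsilon$, it does not divide $\xi-\xi'$. So the last expression is at least $\frac\epsilon2|1-e^{2\pi i/|S|}|^2$.
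\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Given $F\in\Sur(A,S)$, put $s_i:=F(x_i)$ and $s_0:=1$. Call $w\in S$ \emph{frequent} if it occurs at least $\sqrt n$ times among $s_1,\dots,s_n$. Let $W$ be the additive subgroup generated by the frequent elements. Let $U$ be the additive subgroup generated by the products $s_iw$ with $0\le i\le n$ and $w$ frequent. Then $W\subset U$. At most $|S|\sqrt n$ of $s_1,\dots,s_n$ lie outside $W$, so a given $W$ arises from at most $e^{o(n)}|W|^n$ maps $F$.

Let $\eta:=e^{-c_S\sqrt n}$, and let $Y:=\sum\xi_{x_j}s_j$, the sum being over those $j\ge1$ for which $s_j$ is frequent. A nontrivial character of $W$ is nontrivial on some frequent element. Lemma \ref{decay} and Fourier inversion on $W$ therefore give
\begin{equation}\label{Y}
\left|\Prob(Y=y)-|W|^{-1}\right|\le\eta\qquad\text{for all }y\in W.
\end{equation}

\emph{Case 1: $W=S$.} These maps play the role of Wood's codes. Condition on all coefficients other than the linear ones. This determines $\mathcal E$. By \eqref{Y}, each $F(f_j)$ then vanishes with probability within $\eta$ of $|S|^{-1}$, independently for different $j$. The summand for $F$ is thus $O(n\eta|S|^{-n})$, and these maps contribute $o(1)$.

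The terms $|S|^{-n-u}$ for the maps with $W\neq S$ add up to at most $2^{-n}e^{o(n)}$. It remains to bound the sum of $\Prob(F(f)=0)^{n+u}$ over these maps.

\emph{Case 2: $W\ne U$.} Each generator $s_iw$ of $U$ is the image of at least $\sqrt n$ monomials of degree at most $2$. Hence $|\E\psi(F(f))|\le\eta$ for every additive character $\psi$ of $S$ that is nontrivial on $U$. Fourier inversion on $S$ gives
\[\Prob(F(f)=0)\le|U|^{-1}+\eta\le(2|W|)^{-1}+\eta.\]
These maps contribute at most $2^{-n}e^{o(n)}$.

\emph{Case 3: $W=U\neq S$.} Now $W$ is stable under multiplication by the $s_i$, which generate $S$. So $W$ is a proper ideal. Given all other coefficients, the condition $F(f)\in W$ determines the constant term of $f$ modulo the characteristic of $S/W$. Hence $\Prob(F(f)-Y\in W)\le1-\epsilon$. Since $Y$ is independent of $F(f)-Y$, \eqref{Y} gives
\[\Prob(F(f)=0)\le(1-\epsilon)(|W|^{-1}+\eta).\]
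These maps contribute at most $(1-\epsilon)^ne^{o(n)}$, which completes the proof.
\end{proof}

\section{Chains of prime ideals}\label{secchain}

From now on, $n$ is large, and all asymptotic notation depends only on $\epsilon$, $d$ and $(H_n)$. We put $I_0:=(f_1,\dots,f_{n+2})$. For a prime ideal $\p\subset A$, we write
\[\rho(\p):=\Prob(f\in\p),\qquad\dim\p:=\dim(A/\p).\]
In this section we bound the probability that $I_0$ lies in some member of a given family of maximal ideals. The family may be infinite, so we do not sum over its members.

\subsection{Preliminaries}

Call $\p$ \textbf{vertical} if it contains a prime number, and \textbf{horizontal} otherwise. We use two standard facts of dimension theory. First, the transcendence degree of $A/\p$ over the prime field is $\dim\p$ in the vertical case and $\dim\p-1$ in the horizontal case. Second, if $g\notin\p$, then every minimal prime over $\p+(g)$ has dimension $\dim\p-1$.

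Let $Z\subset\mathbb P^n_\Z$ be an integral closed subscheme. We write $\deg Z$ for its degree over $\F_p$ if it lies in the fiber over $p$, and for the degree of $Z_{\mathbb Q}$ otherwise. Let $\|G\|$ be the sum of the absolute values of the coefficients of a polynomial $G$. We need the following properties of the height for the Fubini--Study metric; see \cite[\S2]{Fal} and \cite[\S3]{BGS}.

\begin{thm}[Faltings; Bost, Gillet and Soul\'e]\label{height}
Each integral closed subscheme $Z\subset\mathbb P^n_\Z$ has a height $h(Z)\ge0$. When $h$ is extended linearly to cycles, the following hold.
\begin{enumerate}
\item $h(\mathbb P^n_\Z)=\frac12\sum_{i=1}^n\sum_{j=1}^i1/j\le n^2$.
\item If $Z$ lies in the fiber over $p$, then $h(Z)=\deg Z\cdot\log p$.
\item If $Z$ is flat over $\Z$ and $G$ is an integral form of degree $e\ge1$ that does not vanish identically on $Z$, then
\[h(Z\cdot\operatorname{div}G)\le e\,h(Z)+\deg Z\cdot\log\|G\|.\]
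\end{enumerate}
\end{thm}

Put $\Lambda:=\log(2(n+1)^dH_n)$, so that $\log\|f\|\le\Lambda=e^{o(n)}$. For a prime $\p$ with projective closure $Z$, define its \textbf{weight} by
\[\omega(\p):=\begin{cases}\deg Z&\text{if $\p$ is vertical},\\ 2h(Z)+2\Lambda\deg Z&\text{if $\p$ is horizontal}.\end{cases}\]
Always $\omega(\p)\ge1$. If $\p$ is generated by a possibly empty set of variables, then parts (1) and (3) give $\omega(\p)\le2n^2+2\Lambda=e^{o(n)}$.

\begin{notn}
Given a prime $\q$ and $g_1,\dots,g_r\in A$, consider the chains $\q=\q_0\subset\dots\subset\q_r$ in which $g_i\notin\q_{i-1}$ and $\q_i$ is a minimal prime over $\q_{i-1}+(g_i)$. We write $\mathcal Q(\q;g_1,\dots,g_r)$ for the set of their last terms. Its members have dimension $\dim\q-r$.
\end{notn}

\begin{lem}\label{bezout}
Suppose that $g_1,\dots,g_r$ have degree at most $e$, where $e\ge1$. If $\q$ is vertical, the total weight of $\mathcal Q(\q;g_1,\dots,g_r)$ is at most $e^r\omega(\q)$. If $\q$ is arbitrary and $\log\|g_i\|\le\Lambda$ for all $i$, the total weight is at most $(e+1)^r\omega(\q)$.
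\end{lem}

\begin{proof}
By induction we may take $r=1$. Let $Z$ be the projective closure of $\q$, and homogenize $g_1$ to a form $G$ of degree $e$. The primes in question correspond to distinct components of the effective cycle $Z\cdot\operatorname{div}G$. In the vertical case the claim is B\'ezout's theorem. In the horizontal case, each vertical component $Z'$ satisfies $\deg Z'\le2h(Z')$, and the horizontal components have total degree at most $e\deg Z$. So the total weight is at most
\[2\big(e\,h(Z)+\Lambda\deg Z\big)+2\Lambda e\deg Z\le(e+1)\omega(\q).\qedhere\]
\end{proof}

\subsection{Bounds from unused equations}

For $0\le t\le n+1$, put $C(t):=(d+1)^t\sum_{i\le t}\binom{n+2}{i}$. Note that $C(t)=e^{o(n)}$ when $t=o(n)$. For a family $\mathcal F$ of maximal ideals, write
\[\pi(\mathcal F):=\Prob(I_0\subset\m\text{ for some }\m\in\mathcal F).\]

\begin{lem}\label{cover}
Let $\q$ be a prime of dimension $t$, and let $0<\tau\le1$. Suppose that every $\m\in\mathcal F$ contains $\q$ and satisfies $\rho(\m)\le\tau$. Then
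\[\pi(\mathcal F)\le\omega(\q)\,C(t)\,\tau^{n+2-t}.\]
\end{lem}

\begin{proof}
Suppose that $I_0\subset\m\in\mathcal F$. Start from $\q$ and go through $f_1,\dots,f_{n+2}$ in order. If $f_j$ lies in the current prime, do nothing. Otherwise, adjoin $f_j$ and pass to a minimal prime over the resulting ideal that is contained in $\m$. Let $T$ be the set of indices at which the prime changes, so that $|T|\le t$. We end with a prime $\p\in\mathcal Q(\q;(f_j)_{j\in T})$ such that $I_0\subset\p\subset\m$. In particular, $\rho(\p)\le\tau$.

Now fix $T$ and condition on $(f_j)_{j\in T}$. By Lemma \ref{bezout}, there are at most $(d+1)^t\omega(\q)$ candidates for $\p$. A candidate with $\rho(\p)\le\tau$ contains all the remaining $f_j$ with probability at most $\tau^{n+2-t}$. Summing over the candidates and over $T$ gives the bound.
\end{proof}

The factor $C(t)$ is exponentially large when $t$ is comparable to $n$. The next lemma lowers the dimension with auxiliary equations before any $f_j$ is used. It is our version of the swapping argument of \cite{KKS}.

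\begin{lem}[Swapping]\label{swap}
Keep the hypotheses of Lemma \ref{cover}, and let $0\le r\le t$ and $\sigma>0$. Let $\ell$ be a random polynomial of degree at most $2$ such that
\[\Prob(\ell\in\m\smallsetminus\p)\ge\sigma\]
whenever $\m\in\mathcal F$ and $\p$ is a prime with $\q\subset\p\subset\m$ and $\dim\p>t-r$. If $\q$ is vertical, put $b:=2$. Otherwise put $b:=3$, and assume that $\log\|\ell\|\le\Lambda$ always. Then
\[\pi(\mathcal F)\le\omega(\q)\,(b/\sigma)^r\,C(t-r)\,\tau^{n+2-t+r}.\]
\end{lem}

\begin{proof}
Let $\ell_1,\dots,\ell_r$ be copies of $\ell$, independent of each other and of the $f_j$. Let $\mathcal B$ be the event that some $\m\in\mathcal F$ contains both $I_0$ and a member of $\mathcal Q(\q;\ell_1,\dots,\ell_r)$.

First condition on the $f_j$, suppose that $I_0\subset\m\in\mathcal F$, and fix such an $\m$. We try to build a chain inside $\m$. Given $\q_{i-1}\subset\m$, which has dimension $t-i+1>t-r$, we have $\ell_i\in\m\smallsetminus\q_{i-1}$ with probability at least $\sigma$. In that case we can choose $\q_i\subset\m$. Hence $\Prob(\mathcal B)\ge\sigma^r\pi(\mathcal F)$.

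Next condition on the $\ell_i$ instead. The members of $\mathcal Q(\q;\ell_1,\dots,\ell_r)$ have dimension $t-r$ and total weight at most $b^r\omega(\q)$. For each of them, apply Lemma \ref{cover} to the ideals in $\mathcal F$ that contain it. This gives $\Prob(\mathcal B)\le b^r\omega(\q)C(t-r)\tau^{n+2-t+r}$, and the lemma follows.
\end{proof}

\section{Large residue fields}\label{seclarge}

\subsection{Strategy}

Adapting a term from \cite{Map}, we call a maximal ideal $\m\subset A$ \textbf{saturated} if
\[\rho(\m)\le\frac{1+1/n}{N(\m)}.\]
A union bound is enough for saturated ideals. We shall show that every other maximal ideal belongs to one of four families, and bound $\pi$ for each family. We use the parameters
\[\rho_0:=(4d+4)^{-n},\qquad\mu:=n^{-1/2},\qquad k:=\lceil n^{4/5}\rceil.\]
Let $\mathcal M$ be the set of monomials of degree at most $2$. We define a sparse symmetrization of $f$ by
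\[f^*:=\sum_{M\in\mathcal M}\beta_M(\xi_M-\xi'_M)M,\]
where the $\beta_M$ are further independent variables, equal to $1$ with probability $\mu$ and to $0$ otherwise. We put $\rho^*(\p):=\Prob(f^*\in\p)$. Note that $\log\|f^*\|\le\Lambda$.

\begin{defn}
We define four families of maximal ideals $\m\subset A$. A bar denotes reduction modulo $\m$.
\begin{itemize}
\item $\mathcal F_1$ consists of those with $\rho(\m)\le\rho_0$.
\item $\mathcal F_2$ consists of those for which at most $\sqrt n$ of the $\bar x_i$ are nonzero.
\item $\mathcal F_3$ consists of those with $\rho(\m)>\rho_0$ and $\rho^*(\m)\ge13\rho(\m)$.
\item $\mathcal F_4$ consists of those for which there are a set $D\subset\{1,\dots,n\}$ with $|D|\le\sqrt n$ and an additive subgroup $U\subset A/\m$ such that
\[W\cdot W\subset U,\qquad|W|<|U|,\qquad\rho_0<\rho(\m)\le\frac{1+1/n}{|U|},\]
where $W$ is the additive subgroup generated by the $\bar x_i$ with $i\notin D$.
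\end{itemize}
\end{defn}

\subsection{The structure of unsaturated ideals}

\begin{lem}\label{halasz}
Suppose that $\rho^*(\m)<13\rho(\m)$. Then there is an additive subgroup $U\subset A/\m$ such that $\rho(\m)\le(1+1/n)/|U|$ and at most $n^{1/3}$ monomials $M\in\mathcal M$ have $\bar M\notin U$.
\end{lem}

\begin{proof}
Write $q=N(\m)$, $\rho=\rho(\m)$ and $\rho^*=\rho^*(\m)$, and let $p$ be the residue characteristic. For an additive character $\psi$ of $A/\m$, put
\[\phi(\psi):=\sum_{M\in\mathcal M}\left(1-|\E\psi(\xi_M\bar M)|^2\right)=\frac12\sum_{M\in\mathcal M}\E\left|1-\psi\big((\xi_M-\xi_M')\bar M\big)\right|^2.\]
By Minkowski's inequality, $\sqrt{\phi(\psi\psi')}\le\sqrt{\phi(\psi)}+\sqrt{\phi(\psi')}$. For $0\le y\le1$, we have $\sqrt{1-y}\le e^{-y/2}$ and $1-\mu y\ge e^{-2\mu y}$. Fourier inversion therefore gives
\begin{equation}\label{fourier}
\rho\le\frac1q\sum_\psi e^{-\phi(\psi)/2},\qquad\rho^*\ge\frac1q\sum_\psi e^{-2\mu\phi(\psi)}.
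\end{equation}

Let $L:=n^{1/4}$ and $T:=\{\psi:\phi(\psi)\le L\}$. This set contains the trivial character and is closed under inversion. For $\psi\notin T$, we have $e^{-\phi(\psi)/2}\le e^{-L/4}e^{-2\mu\phi(\psi)}$. Hence \eqref{fourier} and our hypothesis give $\rho\le|T|/q+13e^{-L/4}\rho$, and so
\begin{equation}\label{rhoT}
\rho\le(1+1/n)|T|/q.
\end{equation}
On the product set $T^{157}$, we have $\phi\le157^2L$, and thus $e^{-2\mu\phi}\ge1/2$. By \eqref{fourier} and \eqref{rhoT},
\[|T^{157}|\le2q\rho^*<26q\rho\le52|T|.\]

Let $\Gamma$ be the group generated by $T$. We claim that $\Gamma=T^{157}$. Otherwise, for each $0\le i\le52$, there is $\psi_i\in\Gamma$ of word length exactly $3i$ with respect to $T$. The $53$ sets $\psi_iT$ are then disjoint subsets of $T^{157}$, which is impossible.

Let $U$ be the common kernel of the characters in $\Gamma$. Then $|T|/q\le|\Gamma|/q=1/|U|$, so \eqref{rhoT} gives the required bound on $\rho$. Averaging $\phi$ over $\Gamma=T^{157}$ gives
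\[\sum_{M\in\mathcal M}\Prob\big((\xi_M-\xi'_M)\bar M\notin U\big)\le157^2L.\]
Since $U$ is an $\F_p$-subspace, a term with $\bar M\notin U$ equals $\Prob(\xi_M\not\equiv\xi_M'\bmod p)\ge\epsilon$. So there are at most $157^2L/\epsilon\le n^{1/3}$ such terms.
\end{proof}

\begin{lem}\label{class}
Every maximal ideal of $A$ is saturated or belongs to one of $\mathcal F_1,\dots,\mathcal F_4$.
\end{lem}

\begin{proof}
Let $\m\notin\mathcal F_1\cup\mathcal F_2\cup\mathcal F_3$, and take $U$ from Lemma \ref{halasz}. Let $D$ be the set of $i$ such that $x_i$ divides some $M\in\mathcal M$ with $\bar M\notin U$. Then $|D|\le2n^{1/3}\le\sqrt n$. The subgroup $W$ generated by the $\bar x_i$ with $i\notin D$ satisfies $W\cdot W\subset U$. Since $\m\notin\mathcal F_2$, there is $a\notin D$ with $\bar x_a\ne0$. From $\bar x_aW\subset U$ we get $|W|\le|U|$. If the inequality is strict, then $\m\in\mathcal F_4$.

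Otherwise $\bar x_aW=U$. As $a\notin D$, the elements $\bar x_a,\bar x_a\bar x_1,\dots,\bar x_a\bar x_n$ all lie in $U$, so $1,\bar x_1,\dots,\bar x_n\in W$. In particular $W\subset W\cdot W\subset U$, and comparing sizes gives $W=U$. Thus $U$ is a subring containing all the $\bar x_i$. Hence $U=A/\m$, and $\m$ is saturated.
\end{proof}

\subsection{Bounds for the four families}

\begin{lem}\label{F12}
We have $\pi(\mathcal F_1)\le2^{-n}e^{o(n)}$ and $\pi(\mathcal F_2)\le(1-\epsilon)^ne^{o(n)}$.
\end{lem}

\begin{proof}
For $\mathcal F_1$, apply Lemma \ref{cover} with $\q=(0)$, $t=n+1$ and $\tau=\rho_0$. The bound is at most $e^{o(n)}(d+1)^{n+1}2^{n+2}\rho_0=2^{-n}e^{o(n)}$.

Each $\m\in\mathcal F_2$ contains an ideal $\q$ generated by $n-\lfloor\sqrt n\rfloor$ variables. There are $e^{o(n)}$ such $\q$, each of dimension $\lfloor\sqrt n\rfloor+1$ and weight $e^{o(n)}$. Conditioning on all coefficients but the constant term shows that $\rho(\m)\le1-\epsilon$. Now apply Lemma \ref{cover} to each $\q$ with $\tau=1-\epsilon$.
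\end{proof}

\begin{lem}\label{F3}
We have $\pi(\mathcal F_3)\le2^{-n}e^{o(n)}$.
\end{lem}

\begin{proof}
Let $\p$ be a prime with $\dim\p>k$. Some $k$ of the variables are algebraically independent over the prime field modulo $\p$, so the quadratic monomials in them are linearly independent. Given the other coefficients of $f^*$, the condition $f^*\in\p$ determines the image in the prime field of the coefficient of each such monomial. Each coefficient takes a prescribed value there with probability at most $1-\mu\epsilon$. Since $\mu k^2\ge n^{11/10}$, we get
\[\rho^*(\p)\le(1-\mu\epsilon)^{k^2/2}\le\rho_0.\]

Split $\mathcal F_3$ into $O(n)$ families, on each of which $\tau/2<\rho(\m)\le\tau$ for some $\tau\le1$. For $\m$ in such a family and $\p$ as above,
\[\Prob(f^*\in\m\smallsetminus\p)\ge13\rho(\m)-\rho_0\ge12\rho(\m)\ge6\tau.\]
Apply Lemma \ref{swap} with $\q=(0)$, $t=n+1$, $r=n+1-k$, $\ell=f^*$ and $\sigma=6\tau$. The bound for this family is $e^{o(n)}(2\tau)^{-r}C(k)\tau^{r+1}\le2^{-n}e^{o(n)}$.
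\end{proof}

\begin{lem}\label{F4}
We have $\pi(\mathcal F_4)\le2^{-n}e^{o(n)}$.
\end{lem}

\begin{proof}
For each $\m\in\mathcal F_4$, choose $D$ and $U$ as in the definition, and put $n':=n-|D|$. We record the following data:
\begin{itemize}
\item the residue characteristic $p$ and the set $D$;
\item the integers $w<v$ with $|W|=p^w$ and $|U|=p^v$;
\item the space $K\subset\F_p^{n'}$ of linear relations among the $\bar x_i$ with $i\notin D$, which has codimension $w$.
\end{itemize}
Since $p^v\le2/\rho_0$, we have $v=O(n)$. Let $\mathcal F$ be the family of ideals with given data.

All members of $\mathcal F$ contain the vertical prime $\q$ generated by $p$ and lifts of the linear forms in $K$. The ring $A/\q$ is a polynomial ring over $\F_p$. Its variables are the $x_i$ with $i\in D$ and $w$ of the other $x_i$, which we call $y_1,\dots,y_w$. Thus $\omega(\q)=1$ and $t:=\dim\q=w+|D|$. Put $r:=\max(0,t-k)$, so that $r\le w$ and $t-r\le k$.

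Let $\ell$ be a lift to $A$ of a uniformly random quadratic form in $y_1,\dots,y_w$ over $\F_p$. For $\m\in\mathcal F$, reduction modulo $\m$ is a linear map from the space of these forms to $U$. Therefore $\Prob(\ell\in\m)\ge p^{-v}$. Now let $\p\supset\q$ be a prime with $\dim\p>t-r$. This forces $r>0$, and so $\dim\p>k$. At least $k-|D|\ge k/2$ of the $y_i$ are then algebraically independent modulo $\p$. Hence
\[\Prob(\ell\in\p)\le p^{-k^2/8}\le p^{-v-n}.\]
We may therefore apply Lemma \ref{swap} with $b=2$, $\sigma=(1-2^{-n})p^{-v}$ and $\tau=(1+1/n)p^{-v}$. Since $n+2-t=n'-w+2$, we obtain
\[\pi(\mathcal F)\le e^{o(n)}\,2^w\,p^{-v(n'-w+2)},\]
uniformly in the data.

There are at most $4p^{w(n'-w)}$ choices for $K$. Summing over them and using $v\ge w+1$, we get at most
\[e^{o(n)}\,2^w\,p^{-(v-w)(n'-w)-2v}\le e^{o(n)}\,2^w\,p^{-n'-w-2}\le e^{o(n)}\,2^{-n}\,p^{-2}.\]
There are $e^{o(n)}$ choices for $(D,w,v)$, and $\sum_pp^{-2}$ converges. This proves the lemma.
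\end{proof}

\subsection{Proof of Theorem \ref{large}}

Since $u\ge2$, we have $I_0\subset I$. By Lemmas \ref{class}--\ref{F4}, the probability that $I$ lies in a maximal ideal that is not saturated is at most $e^{-cn}$ for $n\ge n_0$. Here $c>0$ and $n_0$ do not depend on $u$ or $B$.

There are at most $q^n$ maximal ideals of norm $q$. A saturated one contains $I$ with probability at most $((1+1/n)/q)^{n+u}$. So the probability that $I$ lies in a saturated maximal ideal of norm greater than $B$ is at most
\[\Big(1+\frac1n\Big)^n\sum_{q>B}\Big(\frac{1+1/n}{q}\Big)^u\le3\sum_{q>B}\Big(\frac3{2q}\Big)^u.\]
This proves Theorem \ref{large}, and with it Theorems \ref{main} and \ref{forms}. \qed

\end{document}
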